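\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb N}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\pt}{\mathbin{\widehat\otimes_\pi}}
\newcommand{\inj}{\mathbin{\widehat\otimes_\varepsilon}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\id}{\mathrm{id}}

\title[The Schur property for projective tensor products]{The Schur property for projective tensor products and weak compactness in Lebesgue--Bochner spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
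A Banach space has the Schur property if its weakly null sequences are norm null. We show that this property is not preserved by projective tensor products: there is a Schur space $X$ with an unconditional basis such that $X\pt X$ fails even the Dunford--Pettis property.

For the same $X$, the space $L_1([0,1],X)$ does not embed into a strongly weakly compactly generated space. This answers a question of Schl\"uchtermann and Wheeler in the negative. Both proofs use stochastically independent copies of a random $\ell_1$-sequence.

We also construct a Schur space with a finite-dimensional decomposition whose projective tensor square contains every separable Banach space. Finally, every Banach space is isometric to a $1$-complemented subspace of the projective tensor product of two Schur spaces.
\end{abstract}

\maketitle

\section{Introduction}

Many classes of Banach spaces are defined by the behaviour of weakly compact sets, and it is a classical task to decide which of them are stable under tensor products. A Banach space $Z$ is a \emph{Schur space} if every weakly null sequence in $Z$ is norm null. It has the \emph{Dunford--Pettis property} if $z_n^*(z_n)\to0$ for all weakly null sequences $(z_n)$ in $Z$ and $(z_n^*)$ in $Z^*$. It is \emph{strongly weakly compactly generated} (SWCG) if there is a weakly compact $K\subset Z$ such that, for every weakly compact $L\subset Z$ and $\eps>0$, one has $L\subset nK+\eps B_Z$ for some $n\in\NN$. These notions are related as follows (see \cite{SW} for the second line):
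\begin{gather*}
\text{Schur}\Longrightarrow\text{Dunford--Pettis},\\
\text{separable Schur}\Longrightarrow\text{SWCG}\Longrightarrow\text{weakly sequentially complete}.
\end{gather*}

All Banach spaces below are real. We write $X\pt Y$ and $X\inj Y$ for the completed projective and injective tensor products, see \cite{Ry}. The injective case was settled by Lust in 1975.

\begin{theorem}[\cite{Lu}]
If $X$ and $Y$ are Schur spaces, then so is $X\inj Y$.
\end{theorem}

The projective counterpart is a long-standing problem, discussed for example in \cite{GG,BR,RR}.

\begin{question}\label{q:tensor}
Let $X$ and $Y$ be Schur spaces. Is $X\pt Y$ a Schur space? Does it at least have the Dunford--Pettis property?
\end{question}

The answer is positive if one factor is an $\ell_1$-sum of finite-dimensional spaces. The closest negative results known to us are due to Talagrand and to Bourgain and Pisier.

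\begin{theorem}[\cite{Ta,BP}]
{\rm (a)} There is a separable Schur space $X$ such that $L_1[0,1]\pt X=L_1([0,1],X)$ fails the Dunford--Pettis property.

{\rm (b)} There is a weakly sequentially complete space $X$ with the Radon--Nikod\'ym property such that $X\pt X$ contains $c_0$.
\end{theorem}

In both examples a factor contains $\ell_2$, so neither decides Question \ref{q:tensor}. Our main result answers both parts of it.

\begin{theorem}\label{t:main}
There is a Schur space $X$ with a $1$-unconditional basis such that $X\pt X$ fails the Dunford--Pettis property. In particular, $X\pt X$ is not a Schur space.
\end{theorem}

The space $X$ is a dual space, and its predual gives the following.

\begin{corollary}\label{c:inj}
There is a Banach space $X_*$ whose dual is a Schur space and such that $X_*\inj X_*$ fails the Dunford--Pettis property.
\end{corollary}

Schl\"uchtermann and Wheeler introduced SWCG spaces in 1988 and raised the next question. It was studied further in \cite{LR,Ro1,Ro2,RR}.

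\begin{question}[\cite{SW}]\label{q:SW}
Let $X$ be SWCG and let $\mu$ be a probability measure. Is $L_1(\mu,X)$ SWCG?
\end{question}

Rodr\'iguez \cite{Ro2} showed that, even for a separable Schur space $X$, the functions in a weakly compact subset of $L_1([0,1],X)$ need not take most of their values in one weakly compact subset of $X$. We prove that Question \ref{q:SW} itself has a negative answer.

\begin{theorem}\label{t:SW}
The space $X$ constructed for Theorem \ref{t:main} is SWCG, but $L_1([0,1],X)$ is not isomorphic to a subspace of an SWCG space.
\end{theorem}

We are not aware of an earlier solution of either question; the latest discussion of them known to us is \cite{RR}.

The projective tensor square of a Schur space with an unconditional basis is a separable dual space, so it cannot contain $c_0$. Without unconditionality no restriction on subspaces remains.

\begin{theorem}\label{t:FDD}
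There is a Schur space $X$ with a finite-dimensional decomposition such that every separable Banach space with the bounded approximation property is isomorphic to a complemented subspace of $X\pt X$. In particular, $X\pt X$ contains an isomorphic copy of every separable Banach space.
\end{theorem}

Here $X\pt X$ is separable and has the bounded approximation property, so it has no other complemented subspaces. If the factors are allowed to fail the approximation property, then every space occurs.

\begin{theorem}\label{t:all}
There is a separable Schur space $Y$ such that every Banach space $Z$ is isometric to a $1$-complemented subspace of $X\pt Y$ for some Schur space $X$. If $Z$ is separable, then $X$ can be taken separable.
\end{theorem}

Our use of independence has a parallel in an idea of Gabriyelyan, K\c{a}kol and Plebanek \cite[Propositions 2.1 and 4.5]{GKP}. To show that the weak unit ball of a space containing $\ell_1$ is not Ascoli, they combine an $\ell_1$-sequence with stochastically independent functions. This yields points which accumulate weakly at zero, although each weakly compact set meets only finitely many of suitable neighbourhoods of these points. We take independent copies of a \emph{random} $\ell_1$-sequence. Each copy escapes from weakly compact sets in the same way, while independence forces terms chosen from different copies to tend weakly to zero (Proposition \ref{p:random}). This gives Theorem \ref{t:SW}, and the covariance tensors of the same random vectors give Theorem \ref{t:main}.

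Several other ingredients are borrowed. The use of the dyadic tree and of random nodes in Section \ref{s:tree} is modelled on Talagrand's example \cite{Ta}. The new point there is a norm which dominates the Euclidean norm on each level and yet grows only logarithmically on random selections from different levels. The push-out and the three orthogonal subspaces in Section \ref{s:FDD} follow the method of Pisier \cite{Pi} and Bourgain and Pisier \cite{BP}, with Hadamard matrices in place of Kashin's decomposition. Section \ref{s:all} uses a theorem of Szankowski \cite{Sz} and the factorization of compact operators due to Johnson \cite{Jo} and Figiel \cite{Fi}.

\section{A Schur space on the dyadic tree. Proof of Theorem \ref{t:main}}\label{s:tree}

Let $T_l=\{0,1\}^l$ for $l\in\NN=\{1,2,\dots\}$, and let $T=\bigcup_l T_l$. We call $T_l$ the $l$th \emph{level}. The length of a sequence $t$ is denoted by $|t|$, and its initial segment of length $l$ by $t|l$. For $A\subset T$ put
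\[
A[l]:=\{t|l: t\in A,\ |t|\ge l\},\qquad w(A):=\sup_l \#A[l].
\]
We call $w(A)$ the \emph{width} of $A$. It does not increase on passing to a subset. A branch has width $1$, and the width of a subset of a level is its cardinality.

\begin{lemma}\label{l:glue}
Let $A_1,A_2,\dots$ be finite subsets of $T$ of width at most $m$. Then $w\big(\bigcup_{j\in I}A_j\big)\le 2m$ for some infinite $I\subset\NN$.
\end{lemma}

\begin{proof}
Each level is finite. After passing to a diagonal subsequence, we may therefore assume that for every $l$ the sets $A_j[l]$ are eventually equal to a set $C_l$. Clearly $\#C_l\le m$. Choose $j_1<j_2<\dots$ so that $A_{j_i}[l]=C_l$ whenever $A_{j_1}\cup\dots\cup A_{j_{i-1}}$ contains a node of length at least $l$. Put $A:=\bigcup_iA_{j_i}$.

Suppose that $A[l]\ne\emptyset$, and let $i$ be the least index with $A_{j_i}[l]\neq\emptyset$. Then $A_{j_k}[l]=C_l$ for all $k>i$. Hence $A[l]\subset A_{j_i}[l]\cup C_l$, and this set has at most $2m$ elements.
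\end{proof}

For $k\in\NN$ let $\cA_k$ be the family of all finite $A\subset T$ such that
\begin{itemize}
\item either $w(A)\le k$,
\item or $A$ is contained in one level and $\#A\le 4^k$.
\end{itemize}
This family is closed under subsets, and its members have width at most $4^k$. For a finitely supported $x:T\to\mathbb R$ set
\[
p_k(x):=\max_{A\in\cA_k}\sum_{t\in A}|x(t)|,\qquad \|x\|:=\sum_{k=1}^\infty 2^{-k}p_k(x).
\]
In this section and the next, $X$ is the completion of $c_{00}(T)$ in this norm. We have $\|x\|_\infty\le\|x\|\le\|x\|_1$, and the unit vectors $(e_t)_{t\in T}$ form a normalized $1$-unconditional basis of $X$.

\begin{proposition}\label{p:Schur}
$X$ is a Schur space.
\end{proposition}

\begin{proof}
Otherwise a gliding hump argument gives a normalized weakly null sequence $(x_j)$ whose supports are finite and pairwise disjoint. Let $\sigma(t)$ be the sign of $x_j(t)$ if $t\in\supp x_j$, and let $\sigma(t)=0$ outside all the supports. For $A\subset T$ and $x\in c_{00}(T)$ put $\varphi_A(x):=\sum_{t\in A}\sigma(t)x(t)$.

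\emph{Case 1. There are $k\in\NN$ and $\delta>0$ such that $p_k(x_j)\ge\delta$ for infinitely many $j$.} For these $j$ choose $A_j\in\cA_k$ with $A_j\subset\supp x_j$ and $\varphi_{A_j}(x_j)\ge\delta$. By Lemma \ref{l:glue}, the union $A$ of some infinite subfamily has width at most $m:=2\cdot4^k$. Then $|\varphi_A(x)|\le p_m(x)\le2^m\|x\|$, so $\varphi_A$ extends to an element of $X^*$. But $\varphi_A(x_j)\ge\delta$ for infinitely many $j$, a contradiction.

\emph{Case 2. $\lim_jp_k(x_j)=0$ for every $k$.} Since $\|x_j\|=1$, we can pass to a subsequence and find pairwise disjoint finite sets $K_j\subset\NN$ with
\[
\sum_{k\in K_j}2^{-k}p_k(x_j)>1/2 .
\]
For $k\in K_j$ choose $A_k\in\cA_k$ with $A_k\subset\supp x_j$ and $\varphi_{A_k}(x_j)=p_k(x_j)$. As $|\varphi_{A_k}|\le p_k$, the functional $\varphi:=\sum_j\sum_{k\in K_j}2^{-k}\varphi_{A_k}$ has norm at most $1$. The supports are disjoint, so $\varphi(x_j)>1/2$ for all $j$. This is again a contradiction.
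\end{proof}

The sets of the second kind in $\cA_k$ were included for the sake of the next estimate.

\begin{lemma}\label{l:level}
For all $x\in X$ and $l\in\NN$ we have $\big(\sum_{t\in T_l}x(t)^2\big)^{1/2}\le4\|x\|$.
\end{lemma}

\begin{proof}
We may assume that $x\in c_{00}(T)$. Let $c_1\ge c_2\ge\dots$ list the numbers $|x(t)|$, $t\in T_l$, followed by zeros. Then $c_1+\dots+c_{4^k}\le p_k(x)$, and so $c_i\le4^{-k}p_k(x)$ for $i\ge4^k$. Split the indices into $\{1,2,3,4\}$ and the blocks $4^k<i\le4^{k+1}$, $k\in\NN$. This gives
\[
\Big(\sum_ic_i^2\Big)^{1/2}\le p_1(x)+\sum_{k=1}^\infty2^{k+1}4^{-k}p_k(x)\le 2\|x\|+2\|x\|.\qedhere
\]
\end{proof}

Let $\PP$ be the usual product measure on $\Omega=(\{0,1\}^\NN)^\NN$, and let $\EE$ denote expectation. The coordinates $\omega_1,\omega_2,\dots$ of $\omega\in\Omega$ are independent, uniformly distributed branches of $T$. Define simple functions $f_{n,l}:\Omega\to X$ by
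\[
f_{n,l}(\omega):=e_{\omega_n|l},\qquad n,l\in\NN .
\]
The following proposition is the key to Theorems \ref{t:main} and \ref{t:SW}.

\begin{proposition}\label{p:random}
{\rm (i)} For all $n$, $\omega$ and all finitely supported scalar sequences $(c_l)$,
\[
\Big\|\sum_lc_lf_{n,l}(\omega)\Big\|=\sum_l|c_l|.
\]
{\rm (ii)} Let $N\ge2$, $n_1<\dots<n_N$ and $l_1<\dots<l_N$. Then
\[
\EE\Big\|\sum_{i=1}^Nf_{n_i,l_i}\Big\|^2\le(4\log_2N+3)^2 .
\]
\end{proposition}

\begin{proof}
(i) holds because a finite subset of a branch belongs to every $\cA_k$.

(ii): Let $r:=\lceil4\log_2N\rceil$, and let $G$ be the event that the nodes $\omega_{n_i}|r$, $i\le N$, are pairwise distinct. By independence, two given ones coincide with probability $2^{-r}$. Hence $\PP(\Omega\setminus G)\le N^22^{-r}\le N^{-2}$.

Fix $\omega\in G$ and consider the nodes $\omega_{n_i}|l_i$ with $l_i\ge r$. Their initial segments of length $r$ are distinct, so a set of width at most $k$ contains at most $k$ of them. A level contains at most one of them. Therefore
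\[
\Big\|\sum_{l_i\ge r}f_{n_i,l_i}(\omega)\Big\|\le\sum_{k=1}^\infty k2^{-k}=2 .
\]
There are at most $r-1\le4\log_2N$ other terms, each of norm one. Outside $G$ the norm of the whole sum is at most $N$. So the expectation is at most $(4\log_2N+2)^2+1$.
\end{proof}

We shall apply this estimate through an elementary observation.

\begin{fact}\label{f:null}
A sequence $(y_n)$ in a Banach space is weakly null provided that
\[
\sup_{\#M=N}\Big\|\sum_{n\in M}y_n\Big\|=o(N).
\]
\end{fact}

Indeed, if $y^*(y_n)\ge\delta>0$ for infinitely many $n$, then the supremum is at least $\delta N/\|y^*\|$.

\begin{proof}[Proof of Theorem \ref{t:main} and Corollary \ref{c:inj}]
For $l\in\NN$ define a tensor and a bilinear form by
\[
u_l:=2^{-l}\sum_{t\in T_l}e_t\otimes e_t=\EE(f_{l,l}\otimes f_{l,l}),\qquad b_l(x,y):=\sum_{t\in T_l}x(t)y(t).
\]
By Lemma \ref{l:level}, $b_l$ has norm at most $16$ in $(X\pt X)^*$. Moreover $b_l(u_l)=1$, so $\|u_l\|_\pi\ge1/16$.

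\emph{Step 1. The sequence $(u_l)$ is weakly null in $X\pt X$.} Let $M\subset\NN$ have $N\ge2$ elements. Take independent symmetric signs $(\eps_l)$, independent of $\omega$, and put $\xi:=\sum_{l\in M}\eps_lf_{l,l}$. The mixed terms of $\xi\otimes\xi$ have mean zero, so $\EE(\xi\otimes\xi)=\sum_{l\in M}u_l$. By unconditionality, $\|\xi\|$ does not depend on the signs. Proposition \ref{p:random}(ii) now gives
\[
\Big\|\sum_{l\in M}u_l\Big\|_\pi\le\EE\|\xi\|^2\le(4\log_2N+3)^2,
\]
and Fact \ref{f:null} applies. This already shows that $X\pt X$ is not a Schur space.

\emph{Step 2. The sequence $(b_l)$ is weakly null.} The Schur space $X$ does not contain $c_0$, so its unconditional basis is boundedly complete. Hence $X$ is isometrically the dual of the closed span $X_*$ of the coordinate functionals, see \cite[1.c.10 and 1.b.4]{LT}. Let $K:=B_X\times B_X$, with the weak$^*$ topology on both factors. The space $X_*\inj X_*$ contains all $b_l$, and it embeds isometrically both into $C(K)$ and into $(X\pt X)^*$. For $(x,y)\in K$, Lemma \ref{l:level} gives
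\[
|b_l(x,y)|\le16\,\Big\|\sum_{t\in T_l}x(t)e_t\Big\|\longrightarrow0 .
\]
Thus $(b_l)$ is bounded and pointwise null on $K$. By dominated convergence it is weakly null in $C(K)$. It is therefore weakly null in $X_*\inj X_*$, and hence in $(X\pt X)^*$.

\emph{Step 3.} Since $b_l(u_l)=1$, Steps 1 and 2 show that $X\pt X$ fails the Dunford--Pettis property. The canonical operator $X\pt X\to(X_*\inj X_*)^*$ takes $(u_l)$ to a weakly null sequence, so $X_*\inj X_*$ fails it too.
\end{proof}

\section{Proof of Theorem \ref{t:SW}}

Let $\theta>0$. A bounded sequence $(y_l)$ is a \emph{$\theta$-$\ell_1$-sequence} if $\|\sum c_ly_l\|\ge\theta\sum|c_l|$ for all finitely supported $(c_l)$. The next criterion plays for us the role of \cite[Proposition 2.1]{GKP}. Its proof is the diagonal argument known from the case of $\ell_2(\ell_1)$, cf.\ \cite{SW,KM}.

\begin{proposition}\label{p:fan}
Let $\theta>0$. Suppose that a Banach space $Z$ contains vectors $y_{n,l}$, $n,l\in\NN$, such that
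\begin{enumerate}
\item[{\rm (i)}] $(y_{n,l})_l$ is a $\theta$-$\ell_1$-sequence for every $n$;
\item[{\rm (ii)}] $(y_{n,l_n})_n$ is weakly null whenever $l_1<l_2<\dots$.
\end{enumerate}
Then $Z$ is not isomorphic to a subspace of an SWCG space.
\end{proposition}

\begin{proof}
An isomorphic embedding preserves the hypotheses, possibly with another $\theta$. So it suffices to show that $Z$ is not SWCG. Put $U_{n,l}:=y_{n,l}+\frac\theta2B_Z$, and let $K\subset Z$ be weakly compact.

For fixed $n$, the set $nK$ meets only finitely many of the sets $U_{n,l}$. Otherwise it would contain a $\frac\theta2$-$\ell_1$-sequence. Such a sequence has no weakly convergent subsequence, which contradicts the Eberlein--\v{S}mulian theorem.

Choose $l_1<l_2<\dots$ with $nK\cap U_{n,l_n}=\emptyset$. By (ii), the set $L:=\{y_{n,l_n}:n\in\NN\}\cup\{0\}$ is weakly compact. For every $n$ its element $y_{n,l_n}$ lies outside $nK+\frac\theta2B_Z$. Since $K$ was arbitrary, $Z$ is not SWCG.
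\end{proof}

\begin{proof}[Proof of Theorem \ref{t:SW}]
Let $K$ be the closed absolutely convex hull of the null sequence $(e_t/|t|)_{t\in T}$. Then $K$ is compact, and the increasing union $\bigcup_nnK$ is dense in $X$. By Proposition \ref{p:Schur}, weakly compact subsets of $X$ are norm compact. Hence $K$ witnesses that $X$ is SWCG.

Up to null sets, $(\Omega,\PP)$ is isomorphic to $[0,1]$ with Lebesgue measure. So we may work in $L_1(\PP,X)$ and take $y_{n,l}:=f_{n,l}$. Condition (i) of Proposition \ref{p:fan} holds with $\theta=1$ by Proposition \ref{p:random}(i). Condition (ii) follows from Proposition \ref{p:random}(ii), the Cauchy--Schwarz inequality and Fact \ref{f:null}.
\end{proof}

\section{Proof of Theorem \ref{t:FDD}}\label{s:FDD}

The last two sections use the following standard permanence properties.

\begin{fact}\label{f:perm}
Closed subspaces and $\ell_1$-sums of Schur spaces are Schur spaces. If $H$ is a closed subspace of a Banach space $E$, and $H$ and $E/H$ are Schur spaces, then so is $E$.
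\end{fact}

For the last assertion, note that a weakly null sequence in $E$ is norm null in $E/H$. So it differs by a norm null sequence from a weakly null sequence in $H$.

We shall again write sums of tensors as covariances of random vectors. This time we add to the two random vectors correction terms which make them bounded and leave the covariance unchanged. The corrections come from the next lemma, in which $\mathbf 1$ is the constant function and $I$ is the identity matrix.

\begin{lemma}\label{l:Had}
For every $\delta>0$ there are a nonempty finite set $S$ and orthogonal projections $P^0,P^1,P^2$ on $\ell_2(S)$ such that
\begin{enumerate}
\item[{\rm (a)}] $P^iP^j=0$ for $i\ne j$;
\item[{\rm (b)}] $P^j\mathbf 1=0$ for each $j$;
\item[{\rm (c)}] all entries of the matrices $4P^j-I$ have modulus at most $\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take the $4\times4$ matrix with $-1/2$ on the diagonal and $1/2$ elsewhere, and let $W$ be its $r$th tensor power. Then $W$ is symmetric, $W^2=I$, $W\mathbf 1=\mathbf 1$, and the entries of $W$ are $\pm2^{-r}$. Let $P^0,P^1,P^2$ be the matrices
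\[
\tfrac14(I+\alpha W)\otimes(I+\beta W),\qquad(\alpha,\beta)\in\{-1,1\}^2\setminus\{(1,1)\}.
\]
They are orthogonal projections satisfying (a) and (b). Condition (c) holds as soon as $3\cdot2^{-r}\le\delta$.
\end{proof}

\begin{proposition}\label{p:basis}
Let $Z$ be a Banach space with a basis. Then there are Schur spaces $X_1$ and $X_2$ with finite-dimensional decompositions such that $Z$ is isomorphic to a complemented subspace of $X_1\pt X_2$.
\end{proposition}

\begin{proof}
After renorming, $Z$ has a normalized monotone basis $(z_n)$. The proof has five steps.

\emph{Step 1. Random vectors.} Fix $\delta_n>0$ with $\sum_n\sqrt{\delta_n}\le1/8$. Let $S_n$ and $P_n^j$ be given by Lemma \ref{l:Had} for $\delta_n$. Put
\[
\Omega_n:=S_1\times\dots\times S_n,\qquad H_n:=\ell_2(\Omega_n),\qquad H:=\Big(\sum_nH_n\Big)_{\ell_1}.
\]
Let $Q_n^j:=I\otimes P_n^j$ act on $H_n$ through the last coordinate. These projections also satisfy (a) and (c), with $\delta=\delta_n$. For $\omega\in\Omega_N$ and $n\le N$ put
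\[
\xi_n^j(\omega):=2Q_n^je_{\omega|n}\in H_n .
\]
Expectations in this proof refer to the uniform probability on $\Omega_N$, whose coordinates are independent. We have
\begin{equation}\label{e:orth}
\EE\big(\xi_n^i\otimes\xi_m^j\big)=0\qquad\text{whenever }(n,i)\ne(m,j).
\end{equation}
If $n\ne m$, this follows from (b) by averaging first over the coordinate $\max\{n,m\}$. If $n=m$, the matrix of this tensor is a multiple of $Q_n^iQ_n^j=0$.

Let $c_n:=\EE\|\xi_n^0\|^2$. Put $\chi_n(\omega,\omega'):=1$ if $\omega|n=\omega'|n$, and $\chi_n(\omega,\omega'):=0$ otherwise. The number $\langle\xi_n^0(\omega),\xi_n^0(\omega')\rangle$ is an entry of $4Q_n^0$, so by (c) it is within $\delta_n$ of $\chi_n(\omega,\omega')$. Hence $|c_n-1|\le\delta_n\le1/64$ and
\begin{equation}\label{e:kernel}
\big|c_n^{-1}\langle\xi_n^0(\omega),\xi_n^0(\omega')\rangle-\chi_n(\omega,\omega')\big|\le3\delta_n .
\end{equation}

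\emph{Step 2. The spaces $X_1$ and $X_2$.} Let $D_1$ be the set of all nonempty finite sequences $a=(a_1,\dots,a_N)$ with $a_n\in2^{-n}\mathbb Z$ and $\|\sum a_nz_n\|\le2$. Let $D_2$ consist of the nonempty finite sequences $(1,\dots,1)$. Each $D_j$ is closed under nonempty initial segments and has finitely many members of each length. All entries satisfy $|a_n|\le4$.

Fix $j\in\{1,2\}$. For $a\in D_j$ let $L_a$ be a copy of $\ell_1(\Omega_{|a|})$. For $g\in L_a$ and $n\le|a|$, let $g_n:=\sum_\omega g(\omega)e_{\omega|n}$ be the marginal of $g$ on $\Omega_n$. Define
\begin{gather*}
U_ag:=\sum_{n\le|a|}2a_nQ_n^0g_n\in H,\\
M_a^j:=\{g\in L_a:Q_n^jg_n=0\text{ for all }n\le|a|\}.
\end{gather*}
If $g\in M_a^j$, then $g_n=(I-4Q_n^j)g_n$. By (c), $\|g_n\|_\infty\le\delta_n\|g_n\|_1\le\delta_n\|g\|_1$, and thus $\|g_n\|_2\le\sqrt{\delta_n}\,\|g\|_1$. Consequently,
\begin{equation}\label{e:small}
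\|U_ag\|_H\le8\sum_n\sqrt{\delta_n}\,\|g\|_1\le\|g\|_1\qquad(g\in M_a^j).
\end{equation}

Let $L^j$ and $M^j\subset L^j$ be the $\ell_1$-sums over $a\in D_j$ of the spaces $L_a$ and $M_a^j$. By \eqref{e:small}, the maps $U_a$ define a contraction $U:M^j\to H$. Set
\[
\Delta^j:=\{(-Ug,g):g\in M^j\},\qquad X_j:=(H\oplus_1L^j)/\Delta^j .
\]
The subspace $\Delta^j$ is closed. We write $[h,g]$ for the class of $(h,g)$. Since $\|h-Ug\|+\|g\|\ge\|h\|$ for $g\in M^j$, the map $h\mapsto[h,0]$ is an isometry, and we regard $H$ as a subspace of $X_j$. Both $H$ and $X_j/H\cong L^j/M^j$ are $\ell_1$-sums of finite-dimensional spaces. By Fact \ref{f:perm}, $X_j$ is a Schur space.

\emph{Step 3. The decomposition.} For $m\in\NN$ define a contraction $\Pi_m$ on $H\oplus_1L^j$ as follows. It is the identity on $H_n$ for $n\le m$ and on $L_a$ for $|a|\le m$. It vanishes on $H_n$ for $n>m$. If $|a|>m$, it sends $g\in L_a$ to $g_m\in L_{a|m}$.

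These operators have finite rank, converge pointwise to the identity, and satisfy $\Pi_m\Pi_k=\Pi_{\min\{m,k\}}$. Let $g\in M_a^j$. The vector $(-U_ag,g)$ is fixed by $\Pi_m$ if $|a|\le m$. Otherwise it is mapped to $(-U_{a|m}g_m,g_m)$, where $g_m\in M^j_{a|m}$. So $\Pi_m(\Delta^j)\subset\Delta^j$. The induced projections on $X_j$ have the same three properties, and hence determine a finite-dimensional decomposition.

\emph{Step 4. An operator $J:Z\to X_1\pt X_2$.} For $a\in D_j$ and $\omega\in\Omega_{|a|}$ put $x_a^j(\omega):=[0,e_\omega]$, where $e_\omega\in L_a$. This vector lies in the unit ball of $X_j$. The linear map $g\mapsto[-U_ag,g]$ on $L_a$ vanishes on $M_a^j$, so it factors through $g\mapsto(2Q_n^jg_n)_{n\le|a|}$. Applying it to $g=e_\omega$, we obtain linear maps $\Lambda^j_{a,n}:H_n\to X_j$ such that
\begin{equation}\label{e:corr}
x_a^j(\omega)=\sum_{n\le|a|}a_n\xi_n^0(\omega)+\sum_{n\le|a|}\Lambda^j_{a,n}\xi_n^j(\omega)\qquad\text{for all }\omega .
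\end{equation}

Let $u_n:=\EE(\xi_n^0\otimes\xi_n^0)$, viewed in $X_1\otimes X_2$. Take $a\in D_1$, and let $a'=(1,\dots,1)$ have the same length. By \eqref{e:orth} and \eqref{e:corr},
\[
\EE\big(x_a^1\otimes x_{a'}^2\big)=\sum_na_nu_n,\qquad\text{and so}\qquad\Big\|\sum_na_nu_n\Big\|_\pi\le1 .
\]
Now let $\|\sum_{n\le N}s_nz_n\|\le1$. Rounding each $s_n$ up or down to $2^{-n}\mathbb Z$ changes this vector by at most $1$ in norm. So $(s_n)_{n\le N}$ is a convex combination of members of $D_1$, and $\|\sum s_nu_n\|_\pi\le1$. Thus $Jz_n:=u_n$ defines a contraction $J:Z\to X_1\pt X_2$.

\emph{Step 5. A left inverse of $J$.} For $h=(h_n)\in H$ and $g=(g^a)\in L^j$ the formula
\[
R_n(h,g):=h_n+\sum_{|a|\ge n}2a_nQ_n^0g_n^a
\]
defines an operator of norm at most $8$ which vanishes on $\Delta^j$. It induces an operator $R_n:X_j\to H_n$, which is the $n$th coordinate projection on $H$. Moreover, $R_nx_a^j(\omega)$ equals $a_n\xi_n^0(\omega)$ for $n\le|a|$ and $0$ for $n>|a|$. Define bilinear maps $\Phi_m:X_1\times X_2\to Z$ by
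\[
\Phi_m(x,y):=\sum_{n\le m}c_n^{-1}\langle R_nx,R_ny\rangle z_n .
\]

\textbf{Claim.} \emph{$\|\Phi_m\|\le9$ for every $m$.}

Let $G_j$ consist of the norm-one vectors of the spaces $H_n$ and of all vectors $x_a^j(\omega)$. The unit ball of $X_j$ is the closed absolutely convex hull of $G_j$. So it suffices to consider $x\in G_1$ and $y\in G_2$. If one of them lies in some $H_n$, the sum has at most one nonzero term, of norm at most $8/c_n\le9$.

Otherwise $x=x_a^1(\omega)$ and $y=x_{a'}^2(\omega')$. Let $r\ge0$ be the largest integer not exceeding $\min\{m,|a|,|a'|\}$ such that $\omega|r=\omega'|r$. By \eqref{e:kernel},
\[
\Big\|\Phi_m(x,y)-\sum_{n\le r}a_nz_n\Big\|\le12\sum_n\delta_n\le1 .
\]
The basis is monotone, so $\|\Phi_m(x,y)\|\le3$. This proves the Claim.

For $(x,y)\in G_1\times G_2$ the sequence $\Phi_m(x,y)$ is eventually constant. By the Claim, $(\Phi_m)$ converges pointwise on $X_1\times X_2$ to a bounded bilinear map. Its linearization $\Phi:X_1\pt X_2\to Z$ satisfies
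\[
\Phi(u_n)=c_n^{-1}\,\EE\|\xi_n^0\|^2\,z_n=z_n .
\]
Hence $\Phi J=\id_Z$. So $J$ is an isomorphic embedding, and $J\Phi$ is a projection onto its range.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:FDD}]
Pe\l czy\'nski's universal space $Z$ has a basis and contains a complemented copy of every separable space with the bounded approximation property \cite[2.d.10 and 1.e.13]{LT}. Apply Proposition \ref{p:basis} to $Z$, and put $X:=X_1\oplus_1X_2$. This is a Schur space with a finite-dimensional decomposition, and $X_1\pt X_2$ is complemented in $X\pt X$. In particular $X\pt X$ contains a copy of $C[0,1]$, and hence of every separable Banach space.
\end{proof}

\section{Proof of Theorem \ref{t:all} and final questions}\label{s:all}

We need two published results. The first is due to Szankowski, and the second is Grothendieck's criterion.

\begin{proposition}[\cite{Sz}]\label{p:Sz}
Some closed subspace $V$ of $\ell_1$ fails the approximation property.
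\end{proposition}

\begin{proposition}[{\cite[1.e.4]{LT}}]\label{p:Gr}
If a Banach space $V$ fails the approximation property, then there are $v_k\in V$ and $v_k^*\in V^*$ such that $\sum_k\|v_k\|\|v_k^*\|<\infty$, $\sum_kv_k^*(v)v_k=0$ for all $v\in V$, and $\sum_kv_k^*(v_k)\ne0$.
\end{proposition}

Fix $V$ as in Proposition \ref{p:Sz}. The factorization argument of \cite{Jo,Fi} lets us replace $V^*$ by a Schur space.

\begin{lemma}\label{l:ghost}
There are a separable Schur space $Y$ and a nonzero $u\in V\pt Y$ such that $(F\otimes\id_Y)u=0$ for every bounded finite-rank operator $F:V\to V$.
\end{lemma}

\begin{proof}
Rescale the sequences from Proposition \ref{p:Gr} so that $\sum\|v_k\|<\infty$ and $\|v_k^*\|\to0$. The operator $K:\ell_1\to V^*$ with $Ke_k=v_k^*$ is compact, and
\begin{equation}\label{e:ker}
(v^*(v_k))_k\in\ker K\qquad\text{for every }v^*\in V^* .
\end{equation}
Since $V$ is separable, we may regard $V^*$ as a closed subspace of $\ell_\infty$. The latter has the approximation property, so the compact operator $\ell_1/\ker K\to\ell_\infty$ induced by $K$ is a norm limit of finite-rank operators. Hence $K=\sum_nK_n$, where the operators $K_n:\ell_1\to\ell_\infty$ have finite rank, vanish on $\ker K$, and satisfy $\sum\|K_n\|<\infty$.

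Define $R:\ell_1\to\big(\sum_nK_n(\ell_1)\big)_{\ell_1}$ by $Ra:=(K_na)_n$, and let $Y$ be the closure of its range. By Fact \ref{f:perm}, $Y$ is a separable Schur space. Summing the coordinates gives an operator $\Sigma:Y\to V^*$ with $\Sigma R=K$.

Put $u:=\sum_kv_k\otimes Re_k$. The bounded bilinear form $(v,y)\mapsto(\Sigma y)(v)$ takes the value $\sum v_k^*(v_k)\ne0$ at $u$, so $u\ne0$. Since $R$ vanishes on $\ker K$, \eqref{e:ker} gives $\sum_kv^*(v_k)Re_k=0$ for all $v^*\in V^*$. This proves the assertion for operators of rank one, and hence for all $F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:all}]
Take $Y$ and $u$ from Lemma \ref{l:ghost}, with $\|u\|_\pi=1$. Choose a bilinear form $b$ on $V\times Y$ with $\|b\|=b(u)=1$. The subspace
\[
V_n:=\{v\in V:v(1)=\dots=v(n)=0\}
\]
has finite codimension, so there is a bounded projection $Q_n$ of $V$ onto $V_n$. Fix $1\ge\eps_1\ge\eps_2\ge\dots>0$ with $\eps_n\|Q_n\|\to0$.

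\emph{Step 1. The space $X$.} Let $q:\ell_1(\Gamma)\to Z$ be an operator which maps the open unit ball onto the open unit ball. Take $\Gamma$ countable if $Z$ is separable. Let $Z_n$ be $\ell_1(\Gamma)$ with the equivalent norm $\max\{\|qa\|,\eps_n\|a\|_1\}$. For $a\in\ell_1(\Gamma)$ define
\[
T_a:V\to\Big(\sum_nZ_n\Big)_{\ell_1},\qquad T_av:=(v(n)a)_n .
\]
Then $\|T_a\|\le\|a\|_1$. Let $X$ be the closed linear span of the ranges of all $T_a$. By Fact \ref{f:perm}, $X$ is a Schur space. It is separable if $\Gamma$ is countable.

\emph{Step 2. The embedding.} The map $a\mapsto(T_a\otimes\id_Y)u$ is a linear contraction from $\ell_1(\Gamma)$ into $X\pt Y$. We show that it vanishes on $\ker q$. Since $\id_V-Q_n$ has finite rank, $u=(Q_n\otimes\id_Y)u$. If $qa=0$, then the restriction of $T_a$ to $V_n$ has norm at most $\eps_n\|a\|_1$. Therefore
\[
\|(T_a\otimes\id_Y)u\|_\pi=\|(T_aQ_n\otimes\id_Y)u\|_\pi\le\eps_n\|Q_n\|\,\|a\|_1\longrightarrow0 .
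\]
So there is a contraction $J:Z\to X\pt Y$ with $J(qa)=(T_a\otimes\id_Y)u$ for all $a$.

\emph{Step 3. The projection.} Given $y\in Y$, extend $b(\cdot,y)\in V^*$ to a functional $(\beta_n)\in\ell_\infty=\ell_1^*$ of norm at most $\|y\|$. For $x=(x_n)\in X$ put $\Phi(x,y):=\sum_n\beta_nq(x_n)$. Then
\[
\|\Phi(x,y)\|\le\|x\|\,\|y\|\qquad\text{and}\qquad\Phi(T_av,y)=b(v,y)\,qa .
\]
The vectors $T_av$ span a dense subspace of $X$. Hence $\Phi$ does not depend on the chosen extension, and it is bilinear. Its linearization is a contraction $\Phi:X\pt Y\to Z$ with $\Phi J(qa)=b(u)\,qa=qa$. Thus $J$ is an isometric embedding, and $J\Phi$ is a contractive projection onto $J(Z)$.
\end{proof}

Our constructions leave several natural cases undecided. The spaces in Theorem \ref{t:all} lie in $\ell_1$-sums of rather arbitrary summands, which suggests the first question.

\begin{question}
Let $X$ and $Y$ be closed subspaces of $\ell_1$. Is $X\pt Y$ a Schur space?
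\end{question}

The second concerns the gap between Theorems \ref{t:main} and \ref{t:FDD}.

\begin{question}
Let $X$ be a Schur space with an unconditional basis. Can $X\pt X$ contain an infinite-dimensional reflexive subspace?
\end{question}

Finally, we do not know whether the obstruction used for Theorem \ref{t:SW} is the only one.

\begin{question}
Suppose that $X$ is SWCG and $L_1([0,1],X)$ is not. Must $L_1([0,1],X)$ contain a double sequence as in Proposition \ref{p:fan}?
\end{question}

\end{document}
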